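\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{{\rm {\bf R}}}

\begin{document}
\title{Longest Minimal Spanning Trees and Matchings on Rectifiable Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how long the shortest spanning tree and the shortest matching of $N$ points in the unit square can be. The answers are $(4/3)^{1/4}\sqrt N+O(1)$ and half of this, respectively. This settles the planar case, for these two networks, of a problem studied by Few, by Supowit, Reingold and Plaisted, and by Steele and Snyder. The first formula also holds for the Held--Karp relaxation of the traveling salesman problem.

By comparing these problems with best-packing, we obtain the leading term on every compact two-dimensional rectifiable set whose Minkowski content equals its Hausdorff measure. We also show that in a planar convex body all but $O(\sqrt N)$ points of an extremal configuration have a nearly regular hexagon of neighbors.
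\end{abstract}
\maketitle

\section{Preliminaries.}

How should $N$ points be placed in a square so that the shortest network joining them is as long as possible? The question goes back to Fejes T\'oth \cite{FT40} and Few \cite{Few}. The natural candidate is a piece of the hexagonal lattice. We prove that this candidate is optimal, up to a bounded error, when the network is a spanning tree or a matching.

\subsection{Worst-case network problem.}
Let $\omega_N\subset\R^{d'}$ be a set of $N\geq2$ points. An {\em edge} is a pair $e=\{v,w\}\subset\omega_N$, and its length is $|e|=|v-w|$. Denote by $T(\omega_N)$, $M(\omega_N)$ and $S(\omega_N)$ the least total length of a spanning tree, of $\lfloor N/2\rfloor$ disjoint edges, and of a closed tour through all the points, respectively.

For $U\subset\omega_N$, let $\partial U$ be the set of edges with exactly one end in $U$. For weights $y=(y_e)$ put $y(\partial U):=\sum_{e\in\partial U}y_e$. The {\em Held--Karp relaxation} \cite{HK} of $S$ is
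\begin{equation}\label{HK}
R(\omega_N):=\min\Big\{\sum_e y_e|e|\ :\ y\geq0,\ \ y(\partial U)\geq2\ \text{ for }\ \emptyset\neq U\subsetneq\omega_N\Big\}.
\end{equation}
If $F$ is one of these four quantities and $A\subset\R^{d'}$ is an infinite compact set, we write
$$
F(A,N):=\sup\{F(\omega_N):\ \omega_N\subset A,\ \#\omega_N=N\}.
$$

Let $Q=[0,1]^2$. Few \cite{Few} showed that $S(Q,N)\leq\sqrt{2N}+O(1)$, and Karloff \cite{Kar} lowered the coefficient of $\sqrt N$ to $1.39159$. Supowit, Reingold and Plaisted \cite{SRP} placed the coefficient for matchings between $0.537$ and $0.707$; Karloff's theorem improves the latter to $0.696$. Steele and Snyder \cite{SS89} proved that $T(Q,N)/\sqrt N$ and $S(Q,N)/\sqrt N$ converge, and left the values of the limits open.

For trees, the hexagonal lattice gives the lower bound $(4/3)^{1/4}=1.0745\ldots$. An upper bound is obtained by dividing the coefficient $0.995$ of Chung and Graham \cite{CG} for Steiner trees by the Steiner ratio. Since that ratio is at most $\sqrt3/2$, this route cannot give less than $1.148$. We know of no earlier determination of the constant for $T$, $M$ or $R$.

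\subsection{Best-packing problem.}
Let $\delta(\omega_N)$ be the length of the shortest edge of $\omega_N$, and let $\delta_N(A)$ be the largest value of $\delta(\omega_N)$ for $\omega_N\subset A$. The planar best-packing constant is
$$
C_{\infty,2}:=\lim_{N\to\infty}\delta_N(Q)\sqrt N=(4/3)^{1/4}.
$$
Clearly,
\begin{equation}\label{low}
T(A,N)\geq(N-1)\delta_N(A),\qquad 2M(A,N)\geq(N-1)\delta_N(A).
\end{equation}

Our extension to rectifiable sets draws on Borodachov, Hardin and Saff \cite{BHS}. They regard best-packing as the extreme case of a problem about power sums of distances, namely the Riesz $s$-energy as $s\to\infty$. They compare the two problems by deleting points with close neighbors one at a time, and they use the volume of neighborhoods to count points in the irregular part of a set.

We use the deletion and the volume count in the proof of Theorem \ref{rect}. Our planar results concern power sums over the edges of a network. The shortest edge of a minimal spanning tree has length $\delta(\omega_N)$, so best-packing is again the extreme case. The main ingredient is a sharp inequality between such power sums and area. It shows that here the best-packing constant is already attained at finite exponents.

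\subsection{Notation and definitions.}
We write $|B|$ for the area of $B\subset\R^2$, $\mathcal L_{d'}$ for Lebesgue measure, and $\beta_k$ for the volume of the unit ball of $\R^k$, with $\beta_0=1$. By $\mathcal H_2$ we mean two-dimensional Hausdorff measure, normalized to agree with area in the plane.

A Lipschitz image of a bounded planar set is called {\em $2$-rectifiable}. A set of finite $\mathcal H_2$-measure is {\em $(\mathcal H_2,2)$-rectifiable} if, apart from a null set, it is a countable union of $2$-rectifiable sets. With $A(r)$ denoting the open $r$-neighborhood of $A$, the {\em Minkowski content} is
$$
\mathcal M_2(A):=\lim_{r\to0^+}\frac{\mathcal L_{d'}(A(r))}{\beta_{d'-2}\,r^{d'-2}},
$$
and $\overline{\mathcal M}_2(A)$ is the corresponding upper limit. By \cite[3.2.39]{Fed},
\begin{equation}\label{mink}
\mathcal M_2(K)=\mathcal H_2(K)\quad\text{for every compact $2$-rectifiable set }K.
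\end{equation}
Sets $\omega_N\subset A$ are {\em asymptotically uniformly distributed} if $\#(\omega_N\cap B)/N\to\mathcal H_2(B)/\mathcal H_2(A)$ whenever the boundary of $B\subset A$ relative to $A$ is $\mathcal H_2$-null.

A {\em Delaunay triangulation} of a finite noncollinear set $\omega\subset\R^2$ is a triangulation of its convex hull, with vertex set $\omega$, in which no open circumdisk contains a point of $\omega$. One always exists. If $\#\omega=N$ and $b$ of the points lie on the boundary of the hull, there are $2N-2-b$ triangles. The $b$ edges of the triangulation that lie on this boundary are called {\em boundary edges}.

\section{Main results.}

We begin by recalling the known asymptotics of best-packing, in the case of dimension two.

\begin{theorem}[{\cite[Theorem 2.2]{BHS}}]\label{known}
Let $A\subset\R^{d'}$, $d'\geq2$, be infinite, compact and $(\mathcal H_2,2)$-rectifiable. If $\mathcal M_2(A)=\mathcal H_2(A)$, then $\delta_N(A)\sqrt N\to C_{\infty,2}\mathcal H_2(A)^{1/2}$. If $\overline{\mathcal M}_2(A)>\mathcal H_2(A)$, then the upper limit of $\delta_N(A)\sqrt N$ exceeds $C_{\infty,2}\mathcal H_2(A)^{1/2}$.
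\end{theorem}

Our first theorem solves the worst-case problem for $T$, $M$ and $R$ in a convex body, up to a bounded error.

\begin{theorem}\label{convex}
Let $A\subset\R^2$ be a compact convex set with positive area and perimeter $P$, and put $\tau_N:=C_{\infty,2}(|A|/N)^{1/2}$. For every $N\geq2$,
\begin{gather}
(N-1)\tau_N\leq T(A,N)\leq N\tau_N+P/2,\label{c1}\\
(N-1)\tau_N\leq2M(A,N)\leq R(A,N)\leq N\tau_N+P.\label{c2}
\end{gather}
In particular, each of $T(Q,N)$, $2M(Q,N)$ and $R(Q,N)$ equals $(4/3)^{1/4}\sqrt N+O(1)$.
\end{theorem}

The leading term persists on the sets covered by Theorem \ref{known}.

\begin{theorem}\label{rect}
Let $A\subset\R^{d'}$, $d'\geq2$, be infinite, compact and $(\mathcal H_2,2)$-rectifiable, and let $F$ be one of $T$, $2M$, $R$. If $\mathcal M_2(A)=\mathcal H_2(A)$, then
\begin{equation}\label{limit}
\lim_{N\to\infty}\frac{F(A,N)}{\sqrt N}=C_{\infty,2}\,\mathcal H_2(A)^{1/2}.
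\end{equation}
If $\overline{\mathcal M}_2(A)>\mathcal H_2(A)$, the upper limit is strictly larger than the right-hand side.

If $A$ is $2$-rectifiable and $\mathcal H_2(A)>0$, then any $N$-point sets $\omega_N\subset A$ with $F(\omega_N)/F(A,N)\to1$ are asymptotically uniformly distributed.
\end{theorem}

On the unit sphere in $\R^3$, for instance, the longest minimal spanning tree has length $(8\pi N/\sqrt3)^{1/2}(1+o(1))$.

Uniform distribution of worst-case sets in a cube was established by Snyder and Steele \cite{SS95}. The next result describes such sets at the scale of a single edge.

\begin{theorem}\label{hex}
Let $A$, $P$ and $\tau_N$ be as in Theorem \ref{convex}, let $F$ be one of $T$, $2M$, $R$, and let $D\geq0$ and $0<\epsilon\leq1/10$. Suppose that $\omega_N\subset A$ is noncollinear and $F(\omega_N)\geq N\tau_N-D$. Fix any Delaunay triangulation of $\omega_N$. Then, with at most
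$$
\frac{c\,(P+D)}{\epsilon^2\,\tau_N}
$$
exceptions, each point of $\omega_N$ is surrounded by exactly six triangles, and all sides of these triangles have length within $\epsilon\tau_N$ of $\tau_N$. The constant $c$ is absolute.
\end{theorem}

If $F(\omega_N)=F(A,N)-O(1)$, then $D$ can be taken bounded by Theorem \ref{convex}, and there are $O(\epsilon^{-2}\sqrt N)$ exceptions.

We now turn to other exponents. Let $m_p(\omega_N)$ be the power mean of order $p$ of the edge lengths of a minimal spanning tree of $\omega_N$. These lengths do not depend on which minimal tree is chosen, and $m_{-\infty}(\omega_N)=\delta(\omega_N)$.

\begin{proposition}\label{means}
Let $A\subset\R^2$ be a compact convex set of positive area. For every $p\in[-\infty,2)$,
$$
\lim_{N\to\infty}\ \sqrt N\sup_{\omega_N\subset A}m_p(\omega_N)=C_{\infty,2}|A|^{1/2}.
$$
\end{proposition}

The exponent $2$ must be excluded: points clustered at the four corners of $Q$ give a sum of squared edge lengths close to $3$, which exceeds $C_{\infty,2}^2$. Gilbert and Pollak \cite{GP} showed that this sum is bounded in $Q$. The best bound we know of is $3.411$, due to Aichholzer et al.\ \cite{Aic}, and it can be improved as follows.

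\begin{proposition}\label{squares}
For every finite subset of $Q$, the squared edge lengths of a minimal spanning tree add up to at most $2+2/\sqrt3<3.155$.
\end{proposition}

{\bf Remarks.} We do not determine the constant for tours. Theorem \ref{convex} shows that the hexagonal lattice is asymptotically the worst case for the relaxation $R$, but $R$ can be smaller than $S$. Sets of dimension three or more are not treated.

The edge weights used below are, up to a factor $\pi$, the exterior dihedral angles of the ideal hyperbolic polyhedron associated with a Delaunay triangulation. The cut inequalities for these angles are due to Rivin \cite{Riv}; see also \cite{HRS}. Dillencourt \cite{Dil} and Dillencourt and Smith \cite{DS} used angle arguments of this kind to study toughness and perfect matchings in Delaunay triangulations. We include a short proof of the inequalities we need.

The closest earlier sharp estimate known to us is Fejes T\'oth's theorem on disks none of which contains the center of another \cite{FT65}. It bounds the sum of the squared nearest-neighbor distances, whereas a network must also join clusters of points to one another.

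\section{Proofs.}

Let $\sigma$ be a triangle with angles $\theta_1,\theta_2,\theta_3$ and opposite sides of lengths $\ell_1,\ell_2,\ell_3$. For $p=1,2$ define
$$
\Phi_p(\sigma):=\frac1\pi\sum_{i=1}^3\Big(\frac\pi2-\theta_i\Big)\ell_i^p,
\qquad
V(\sigma):=\sum_{i=1}^3\Big(\theta_i-\frac\pi3\Big)^2.
$$
Let $t(\sigma)$ be the side of the equilateral triangle with the same area, so that $|\sigma|=\sqrt3\,t(\sigma)^2/4$.

\begin{lemma}\label{tri}
For every triangle $\sigma$,
\begin{equation}\label{t1}
\Phi_2(\sigma)\leq\frac2{\sqrt3}|\sigma|
\qquad\text{and}\qquad
\Phi_1(\sigma)\leq\frac{t(\sigma)}2\Big(1-\frac{V(\sigma)}{1000}\Big).
\end{equation}
\end{lemma}

{\bf Proof.} Put $\phi_i:=\pi/2-\theta_i$. Then $\phi_1+\phi_2+\phi_3=\pi/2$, and $\phi_j+\phi_k=\theta_i$ whenever $\{i,j,k\}=\{1,2,3\}$. Dropping the altitude onto the $i$-th side gives
\begin{equation}\label{cot}
\ell_i^2=2|\sigma|(\cot\theta_j+\cot\theta_k).
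\end{equation}
Hence, with $g(\theta):=\theta\cot\theta$,
$$
\Phi_2(\sigma)=\frac{2|\sigma|}\pi\sum_{i=1}^3(\phi_j+\phi_k)\cot\theta_i=\frac{2|\sigma|}\pi\sum_{i=1}^3g(\theta_i).
$$
The expansion $g(\theta)=1-2\sum_{n\geq1}\zeta(2n)(\theta/\pi)^{2n}$ shows that $g''\leq-2/3$ on $(0,\pi)$. Taylor's formula at $\pi/3$ therefore gives $\sum_i g(\theta_i)\leq\pi/\sqrt3-V(\sigma)/3$. Thus
\begin{equation}\label{t2}
\Phi_2(\sigma)\leq\frac2{\sqrt3}|\sigma|\Big(1-\frac{V(\sigma)}{\sqrt3\,\pi}\Big)=\frac{t(\sigma)^2}2\Big(1-\frac{V(\sigma)}{\sqrt3\,\pi}\Big),
\end{equation}
which contains the first inequality in (\ref{t1}).

If $\sigma$ is not obtuse, the numbers $\phi_i/\pi$ are nonnegative and have sum $1/2$. Then $\Phi_1^2\leq\Phi_2/2$ by the Cauchy--Schwarz inequality, and the second inequality in (\ref{t1}) follows from (\ref{t2}).

Now let $\theta_3>\pi/2$. Put $\gamma:=\theta_1+\theta_2<\pi/2$ and $\chi:=\pi/2-\gamma$. Since $\phi_1=\theta_2+\chi$, $\phi_2=\theta_1+\chi$ and $\phi_3=-\chi$, we have
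$$
\pi\Phi_1(\sigma)=\theta_2\ell_1+\theta_1\ell_2+\chi(\ell_1+\ell_2-\ell_3).
$$
The coefficients $\theta_2,\theta_1,\chi$ are positive with sum $\pi/2$, so
\begin{equation}\label{t3}
2\pi\,\Phi_1(\sigma)^2\leq\theta_2\ell_1^2+\theta_1\ell_2^2+\chi(\ell_1+\ell_2-\ell_3)^2.
\end{equation}
By (\ref{cot}) and the concavity of $g$,
\begin{align*}
\theta_2\ell_1^2+\theta_1\ell_2^2&=2|\sigma|\big(g(\theta_1)+g(\theta_2)-\gamma\cot\gamma\big)\\
&\leq2|\sigma|\gamma\Big(\cot\frac\gamma2-\cot\gamma\Big)=2|\sigma|\frac\gamma{\sin\gamma}\leq\pi|\sigma|.
\end{align*}
If $\rho$ is the inradius, then $\ell_1+\ell_2-\ell_3=2\rho\cot(\theta_3/2)$ and $|\sigma|=\rho^2\prod_i\cot(\theta_i/2)$. Using $\tan(\theta/2)\leq2\theta/\pi$ on $[0,\pi/2]$, we get
$$
\chi(\ell_1+\ell_2-\ell_3)^2=4|\sigma|\,\chi\tan\frac{\theta_1}2\tan\frac{\theta_2}2\tan\frac\gamma2
\leq\frac{32}{\pi^3}|\sigma|\,\theta_1\theta_2\,\gamma\chi\leq\frac\pi8|\sigma|,
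$$
because $\theta_1\theta_2$ and $\gamma\chi$ are each at most $\pi^2/16$. Now (\ref{t3}) yields $\Phi_1(\sigma)^2\leq9|\sigma|/16$, and hence
$$
\Phi_1(\sigma)\leq\frac34\,3^{1/4}\,\frac{t(\sigma)}2<0.99\,\frac{t(\sigma)}2.
$$
Since $V(\sigma)\leq2\pi^2/3<7$, Lemma \ref{tri} is proved.

\medskip
Next fix a finite noncollinear set $\omega\subset\R^2$ and a Delaunay triangulation of it. Let $E_b$ be the set of boundary edges. For a side $e$ of a triangle $\sigma$, let $\theta(\sigma,e)$ be the angle of $\sigma$ opposite to $e$. For each edge $e$ of the triangulation define
\begin{equation}\label{weights}
x_e:=\frac1\pi\sum_{\sigma\supset e}\Big(\frac\pi2-\theta(\sigma,e)\Big)+\frac12\,{\bf 1}_{E_b}(e),
\end{equation}
and put $x_e:=0$ for all other pairs of points. Collecting terms triangle by triangle, we obtain
\begin{equation}\label{sum}
\sum_ex_e|e|^p=\sum_\sigma\Phi_p(\sigma)+\frac12\sum_{e\in E_b}|e|^p,\qquad p=1,2.
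\end{equation}

\begin{lemma}\label{tree}
{\rm(a)} There is a random spanning tree of $\omega$ that contains each edge $e$ with probability $x_e$.

{\rm(b)} The weights $y:=x+\frac12{\bf 1}_{E_b}$ satisfy the constraints in {\rm(\ref{HK})}.
\end{lemma}

{\bf Proof.} We use the standard duality between the triangulation and the Voronoi cells of $\omega$. Two cells can share a segment only if their centers $v,w$ form an edge $e$ of the triangulation.

For such an edge choose coordinates with $v=(0,0)$ and $w=(\ell,0)$, $\ell>0$. Let $\theta$ and $\theta'$ be the opposite angles in the triangles above and below $e$, with the value $0$ if the triangle is absent. The cells of $v$ and $w$ intersect in the set of points $(\ell/2,h)$ with
$$
-\frac\ell2\cot\theta'\leq h\leq\frac\ell2\cot\theta;
$$
the finite endpoints are the circumcenters. Seen from $v$, or from $w$, this set subtends the angle $\pi-\theta-\theta'$, which equals $\pi x_e$ by (\ref{weights}).

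Let $u$ be a uniformly distributed unit vector. Almost surely, the function $v\mapsto v\cdot u$ is injective on $\omega$, and none of the rays $\{v+su:s>0\}$, $v\in\omega$, meets a Voronoi vertex. Let $v^*$ be the point of $\omega$ at which $v\cdot u$ is largest. The ray from $v^*$ stays in the cell of $v^*$. For $v\neq v^*$, the ray from $v$ leaves the cell of $v$, at some parameter $s>0$, through the side shared with a point $w$. Call $w$ the {\em parent} of $v$. From $|v+su-w|=s$ we get
$$
(w-v)\cdot u=\frac{|w-v|^2}{2s}>0.
$$
Thus passing repeatedly to the parent leads from any point to $v^*$, and the edges joining points to their parents form a spanning tree.

By the computation above, $w$ is the parent of $v$ with probability $x_e/2$, where $e=\{v,w\}$. The same holds with $v$ and $w$ exchanged, and the two events are disjoint. This proves (a).

Let $\emptyset\neq U\subsetneq\omega$, and let $q$ be the probability that $v^*\in U$. If $v^*\notin U$, the point of $U$ with the largest value of $v\cdot u$ has its parent outside $U$. The expected number of points of $U$ with parent outside $U$ is $x(\partial U)/2$, so $x(\partial U)\geq2(1-q)$. The same argument for the complement gives
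$$
x(\partial U)\geq2\max(q,1-q)\geq1.
$$
If $U$ contains all or none of the points on the boundary of the hull, then $q\in\{0,1\}$ and $x(\partial U)\geq2$. Otherwise $\partial U$ contains at least two boundary edges, and $y(\partial U)\geq x(\partial U)+1\geq2$. Lemma \ref{tree} is proved.

\medskip
We also need some general properties of $R$. They rest on two published facts about finite sets in $\R^{d'}$.

First, the minimum in (\ref{HK}) is attained by weights with $y(\partial\{v\})=2$ for every point $v$. This is the parsimonious property of Goemans and Bertsimas \cite{GB}. It needs only the triangle inequality, so it remains true for labeled points some of which coincide.

Second, let $O\subset\omega$ have even cardinality. Suppose that $y\geq0$ and that $y(\partial U)\geq1$ whenever $\#(U\cap O)$ is odd. Then $O$ has a perfect matching of length at most $\sum_e y_e|e|$. This is the theorem of Edmonds and Johnson on joins \cite{EJ}, combined with the triangle inequality.

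We set $R(\omega):=0$ if $\#\omega\leq1$. Part (a) of the next lemma is classical \cite{HK}, \cite{Wol}. Part (d) is the deletion argument from the proof of \cite[Proposition 3.1]{BHS}; similar arguments for tours appear in \cite{Mor}.

\begin{lemma}\label{props}
Let $\omega,\omega'\subset\R^{d'}$ be finite nonempty sets.

{\rm(a)} $T(\omega)\leq R(\omega)$ and $2M(\omega)\leq R(\omega)$.

{\rm(b)} If $\omega$ and $\omega'$ are disjoint, then $R(\omega\cup\omega')\leq R(\omega)+R(\omega')+2\,{\rm dist}(\omega,\omega')$.

{\rm(c)} If $f$ maps $\omega$ onto $\omega'$ and $|f(v)-v|\leq r$ for all $v$, then $R(\omega)\leq R(\omega')+2r\,\#\omega$.

{\rm(d)} If $\omega\subset A$ and $\#\omega=n$, then $R(\omega)\leq2\sum_{k=2}^n\delta_k(A)$.
\end{lemma}

{\bf Proof.} (a) Let $y$ be admissible in (\ref{HK}). Let $k(s)$ be the number of components of the graph on $\omega$ formed by the edges of length at most $s$. Kruskal's algorithm gives $T(\omega)=\int_0^\infty(k(s)-1)\,ds$. When $k(s)\geq2$, adding the constraints for the components shows that the edges longer than $s$ have total weight at least $k(s)$. Integrating in $s$, we get $T(\omega)\leq\sum_e y_e|e|$.

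For matchings, apply the second fact above to $y/2$, taking for $O$ the set $\omega$ or $\omega$ without one point.

(b) Use optimal weights on $\omega$ and on $\omega'$, and give weight $2$ to a shortest edge between the two sets.

(c) Regard $(f(v))_{v\in\omega}$ as a family of labeled points. Its value of $R$ is at most $R(\omega')$, since repeated points can be attached by edges of weight $2$ and length $0$. Take optimal weights for this family with all degrees equal to $2$. Their total is $\#\omega$, and replacing each $f(v)$ by $v$ lengthens each edge by at most $2r$.

(d) Some point of $\omega$ lies within $\delta_n(A)$ of another. Delete it, apply (b), and repeat. Lemma \ref{props} is proved.

\medskip
{\bf Proof of Theorem \ref{convex}. Lower estimates.} The hexagonal lattice with minimal distance $\tau_N$ has $2/(\sqrt3\,\tau_N^2)=N/|A|$ points per unit area. Averaging over its translates, we find one with at least $N$ points in $A$. Hence $\delta_N(A)\geq\tau_N$, and the left inequalities in (\ref{c1}) and (\ref{c2}) follow from (\ref{low}). The middle inequality in (\ref{c2}) is Lemma \ref{props}(a).

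{\bf Upper estimates.} Let $\omega_N\subset A$. If $\omega_N$ is collinear, it spans a segment of length at most $P/2$, so $T(\omega_N)\leq P/2$ and $R(\omega_N)\leq P$.

Otherwise take a Delaunay triangulation. It has fewer than $2N$ triangles, and their total area is at most $|A|$. By Lemma \ref{tri} and the Cauchy--Schwarz inequality,
$$
\sum_\sigma\Phi_1(\sigma)\leq3^{-1/4}\sum_\sigma|\sigma|^{1/2}\leq3^{-1/4}(2N|A|)^{1/2}=N\tau_N.
$$
The boundary edges form a convex polygon inside $A$, so their total length is at most $P$. Lemma \ref{tree} and (\ref{sum}) now give
\begin{equation}\label{up}
T(\omega_N)\leq\sum_\sigma\Phi_1(\sigma)+\frac P2,
\qquad
R(\omega_N)\leq\sum_\sigma\Phi_1(\sigma)+P.
\end{equation}
This completes the proof of Theorem \ref{convex}.

\medskip
{\bf Proof of Theorem \ref{rect}.} By (\ref{low}) and Lemma \ref{props}(a), we have $F(A,N)\geq(N-1)\delta_N(A)$. Theorem \ref{known} then gives the lower estimate in (\ref{limit}), as well as the assertion about $\overline{\mathcal M}_2(A)>\mathcal H_2(A)$.

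Assume that $\mathcal M_2(A)=\mathcal H_2(A)$. It suffices to prove the upper estimate for $F=R$. By Theorem \ref{known} there is a constant $c_A$ with $\delta_k(A)\leq c_Ak^{-1/2}$ for all $k\geq2$. Lemma \ref{props}(d) therefore yields
\begin{equation}\label{crude}
R(\omega)\leq4c_A(\#\omega)^{1/2}\quad\text{for every finite }\omega\subset A.
\end{equation}

Fix $\epsilon\in(0,1)$. By \cite[3.2.18]{Fed}, there are compact sets $K_1,\ldots,K_m\subset\R^2$ and injections $\psi_i:K_i\to A$ with the following properties. The images are disjoint, each $\psi_i$ and its inverse are $(1+\epsilon)$-Lipschitz, and the set $K:=\bigcup_i\psi_i(K_i)$ satisfies $\mathcal H_2(A\setminus K)<\epsilon$. Cover each $K_i$ by finitely many squares, in such a way that the total area of all the squares is at most
$$
a_\epsilon:=(1+\epsilon)^2\mathcal H_2(A)+\epsilon.
$$
Below, $O(1)$ may depend on $A$ and $\epsilon$, but not on $N$ or on the points.

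A set $\omega\subset K$ of at most $N$ points splits into boundedly many parts, each of which is the image under some $\psi_i$ of a set lying in one square. Apply Theorem \ref{convex} in each square, transfer the weights by $\psi_i$, and join the parts by Lemma \ref{props}(b). The Cauchy--Schwarz inequality gives
\begin{equation}\label{onK}
R(\omega)\leq(1+\epsilon)\,C_{\infty,2}(a_\epsilon N)^{1/2}+O(1).
\end{equation}

Now let $\omega_N\subset A$ be arbitrary, and put $r:=\epsilon^{1/3}N^{-1/2}$. Split $\omega_N$ into $\omega':=\omega_N\cap K(r)$ and $\omega'':=\omega_N\setminus K(r)$. Moving each point of $\omega'$ to a nearest point of $K$, we get from Lemma \ref{props}(c) and (\ref{onK}) that
$$
R(\omega')\leq(1+\epsilon)\,C_{\infty,2}(a_\epsilon N)^{1/2}+2\epsilon^{1/3}\sqrt N+O(1).
$$

Let $X$ be a maximal subset of $\omega''$ with pairwise distances at least $r$. The open balls of radius $r/2$ centered at the points of $X$ are disjoint and lie in $A(r/2)\setminus K(r/2)$. The set $K$ is compact and $2$-rectifiable. By (\ref{mink}) and the assumption on $A$, for large $N$ we have
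$$
\#X\cdot\beta_{d'}(r/2)^{d'}\leq\mathcal L_{d'}(A(r/2))-\mathcal L_{d'}(K(r/2))\leq2\epsilon\,\beta_{d'-2}(r/2)^{d'-2}.
$$
Thus $\#X\leq c_1\epsilon^{1/3}N$, where $c_1$ depends only on $d'$. Every point of $\omega''$ is within $r$ of $X$, so Lemma \ref{props}(c) and (\ref{crude}) give
$$
R(\omega'')\leq\big(4c_Ac_1^{1/2}\epsilon^{1/6}+2\epsilon^{1/3}\big)\sqrt N.
$$
Join $\omega'$ and $\omega''$ by Lemma \ref{props}(b), divide by $\sqrt N$, and let first $N\to\infty$ and then $\epsilon\to0$. This proves (\ref{limit}).

Finally, let $A$ be $2$-rectifiable with $\mathcal H_2(A)>0$, and suppose that $F(\omega_N)/F(A,N)\to1$. By (\ref{mink}), (\ref{limit}) and Lemma \ref{props}(a),
$$
R(\omega_N)/\sqrt N\to C_{\infty,2}\mathcal H_2(A)^{1/2}.
$$
Let $B\subset A$ have null relative boundary, and consider a subsequence along which $\#(\omega_N\cap B)/N$ tends to a limit $q$. The closures of $B$ and $A\setminus B$ are compact and $2$-rectifiable, and they have the same measures as $B$ and $A\setminus B$. Formula (\ref{limit}) applies to each of these closures that is infinite, and a finite one contributes $O(1)$ to $R$. By Lemma \ref{props}(b),
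$$
\mathcal H_2(A)^{1/2}\leq\big(q\,\mathcal H_2(B)\big)^{1/2}+\big((1-q)\,\mathcal H_2(A\setminus B)\big)^{1/2}.
$$
The equality case of the Cauchy--Schwarz inequality forces $q=\mathcal H_2(B)/\mathcal H_2(A)$. Theorem \ref{rect} is proved.

\medskip
{\bf Proof of Theorem \ref{hex}.} Write $\tau=\tau_N$, and for each triangle put
$$
s(\sigma):=\frac\tau4+\frac{|\sigma|}{\sqrt3\,\tau}-\Phi_1(\sigma)
=\frac{(t(\sigma)-\tau)^2}{4\tau}+\Big(\frac{t(\sigma)}2-\Phi_1(\sigma)\Big).
$$
By Lemma \ref{tri},
\begin{equation}\label{slack}
s(\sigma)\geq\frac{(t(\sigma)-\tau)^2}{4\tau}+\frac{t(\sigma)V(\sigma)}{2000}\geq0.
\end{equation}
Lemma \ref{props}(a) and (\ref{up}) give $\sum_\sigma\Phi_1(\sigma)\geq N\tau-D-P$. There are $2N-2-b$ triangles, and $|A|/(\sqrt3\,\tau)=N\tau/2$. Hence
\begin{equation}\label{total}
\sum_\sigma s(\sigma)+\frac{b\tau}4\leq D+P.
\end{equation}

Call $\sigma$ {\em good} if $s(\sigma)\leq c_2\epsilon^2\tau$, where $c_2>0$ is a small absolute constant. For a good triangle, (\ref{slack}) shows that $t(\sigma)/\tau-1$ and the differences $\theta_i-\pi/3$ are $O(c_2^{1/2}\epsilon)$. By (\ref{cot}), we may therefore fix $c_2$ so that every good triangle has its angles within $\epsilon$ of $\pi/3$ and its sides within $\epsilon\tau$ of $\tau$.

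By (\ref{total}), at most $(D+P)/(c_2\epsilon^2\tau)$ triangles are not good, and $b\leq4(D+P)/\tau$. Discard the vertices of those triangles and the $b$ boundary points. Every remaining point is surrounded by good triangles. There are exactly six of them, because $5(\pi/3+1/10)<2\pi<7(\pi/3-1/10)$. Theorem \ref{hex} is proved.

\medskip
{\bf Proof of Proposition \ref{squares}.} A minimal spanning tree minimizes $\sum|e|^p$ among all spanning trees, for every $p>0$. Let $\omega\subset\R^2$ be a finite noncollinear set with convex hull $C$. Lemma \ref{tree}(a), formula (\ref{sum}) and the first inequality in (\ref{t1}) show that a minimal spanning tree $\mathcal T$ of $\omega$ satisfies
\begin{equation}\label{sq}
\sum_{e\in\mathcal T}|e|^2\leq\frac2{\sqrt3}|C|+\frac12\sum_{e\in E_b}|e|^2.
\end{equation}
Suppose that $\omega\subset Q$. The projections of the boundary edges onto either coordinate axis have lengths at most $1$, and these lengths add up to at most $2$. Hence $\sum_{e\in E_b}|e|^2\leq4$, and the required bound follows from (\ref{sq}). For a collinear subset of $Q$ the sum is at most $({\rm diam}\,Q)^2=2$. Proposition \ref{squares} is proved.

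\medskip
{\bf Proof of Proposition \ref{means}.} The lower estimate follows from $m_p(\omega_N)\geq\delta(\omega_N)$ and $\delta_N(A)\geq\tau_N$. Since power means increase with $p$, it is enough to prove the upper estimate for $0<p<2$.

Let $P$ be the perimeter of $A$. Fix a large integer $n$, and let $Z$ be a noncollinear set of $n$ points dividing the boundary of $A$ into arcs of equal length. Given $\omega_N\subset A$, consider the convex hull of $\omega_N\cup Z$. Its boundary passes through $Z$. Between consecutive points of $Z$ it is a convex arc enclosed by the corresponding arc of the boundary of $A$. So every boundary edge has length at most $P/n$. By (\ref{sq}), a minimal spanning tree $\mathcal T$ of $\omega_N\cup Z$ satisfies
$$
\sum_{e\in\mathcal T}|e|^2\leq\frac2{\sqrt3}|A|+\frac{P^2}{2n}.
$$

Two adjacent edges of a minimal spanning tree make an angle of at least $\pi/3$, so all degrees in $\mathcal T$ are at most $6$. Deleting the points of $Z\setminus\omega_N$ thus leaves a forest on $\omega_N$ with at most $6n$ components. Join them by edges of length at most ${\rm diam}\,A$. H\"older's inequality gives
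$$
(N-1)\,m_p(\omega_N)^p\leq N^{1-p/2}\Big(\frac2{\sqrt3}|A|+\frac{P^2}{2n}\Big)^{p/2}+6n\,({\rm diam}\,A)^p.
$$
Divide by $N^{1-p/2}$, and let first $N\to\infty$ and then $n\to\infty$. Proposition \ref{means} is proved.

\end{document}
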